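\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\mc}{\mathcal}
\newcommand{\ee}{\mathbf e}
\newcommand{\y}{\mathfrak y}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Heat equation for an anharmonic crystal]{Macroscopic evolution of the energy in an anharmonic crystal with conservative noise on the velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

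\begin{abstract}
We study a pinned lattice of anharmonic oscillators in any dimension $d\ge2$. The Hamiltonian dynamics is perturbed by velocity flips and by a random exchange of kinetic energy between neighbors, of arbitrarily small intensity. The potentials are convex with bounded second derivatives, and need not be close to quadratic. Under diffusive scaling the energy profile converges in probability, on every time interval and from every positive Lipschitz temperature profile, to the solution of the non-linear heat equation whose conductivity is given by the Green--Kubo formula. No moment of the energy beyond the first is used. The proof rests on a microscopic Clausius--Duhem inequality, obtained by observing the configuration through a Gaussian noise whose size varies exponentially in space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deriving the heat equation from the dynamics of a non-linear crystal is a basic problem of non-equilibrium statistical mechanics \cite{blr}. The deterministic problem is out of reach, and it is customary to add a noise which conserves the energy and acts only on the velocities. We consider such a dynamics on the $d$-dimensional torus, $d\ge2$. The crystal is pinned, so the energy is the only conserved quantity. We prove that, after a diffusive rescaling of space and time, the temperature follows
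\begin{equation}\label{heat}
\partial_t e(\Theta)=\Div\big(\kappa(\Theta)\nabla\Theta\big),
\end{equation}
where $e$ is the equilibrium energy and $\kappa$ is the Green--Kubo conductivity.

Results of this kind have been confined to harmonic systems. Bernardin \cite{b} treated a harmonic chain with the exchange noise of \cite{bo1}, for one special value of its intensity. For the harmonic chain with velocity flips, Komorowski, Olla and Simon obtained the evolution of the mean profiles and formulated the anharmonic problem as a conjecture \cite{kos}. They recently proved a law of large numbers for the pinned harmonic chain \cite{kos2}. For anharmonic systems, the Green--Kubo formula is known to converge \cite{bo2}, and a weak coupling limit is derived in \cite{lo}. Olla and Sasada \cite{os} proved the \emph{linearized} heat equation for equilibrium fluctuations, in a chain with a nearly quadratic potential and a noise which also moves the positions.

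Two obstacles to the non-linear equation are pointed out in \cite{kos,kos2,os}. The first is the control of large energies. The entropy methods \cite{gpv,yau} need higher moments of the energy, and the entropy does not bound them. The difficulty is most serious when $d\ge2$: already for the Kipnis--Marchioro--Presutti model, pathological trajectories then have finite large deviation cost \cite{h}. The second obstacle is that the current is not a gradient. The usual form of Varadhan's method \cite{v} requires a spectral gap and a sector condition, and a noise on the velocities provides neither.

We never pass to the limit in the local conservation law for the energy. We derive instead the local balance of \emph{entropy}, whose current stays of order one at all temperatures, and combine it with the conservation of the \emph{total} energy. At the macroscopic level this idea comes from the theory of compressible fluids \cite{fn}. Local entropy balances for interacting systems go back to \cite{hol,ffl}, and the convergence of the microscopic entropy to the thermodynamic one was studied in \cite{k}. The entropy of a marginal is of little use here, because its flux contains derivatives in the positions. Our main tool is the entropy of a noisy observation of the whole configuration. De Bruijn's identity \cite{gsv} makes it a sum of local terms, and its flux is a commutator as in \cite{dl}.

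The second obstacle is removed by a Liouville theorem for the first order corrections to local equilibrium. Its proof uses Varadhan's closed forms, a hypocoercive estimate in the spirit of \cite{dms}, and a localized energy estimate related to the Caccioppoli inequality of \cite{ggm}.

Our result does not settle the conjecture of \cite[Section 4]{kos} as it is stated there, for the unpinned chain with flips alone. We use the pinning and a positive exchange rate, and quartic potentials are not covered.

\section{Microscopic dynamics}

\subsection{Periodic lattice of oscillators}
Fix $d\ge2$ and let $\T_n^d=(\Z/n\Z)^d$. A configuration is $\eta=(\eta_x)_{x\in\T_n^d}$, with $\eta_x=(q_x,p_x)\in\R^2$. The Hamiltonian is
\[
\mc H=\sum_x\mc E_x,\qquad \mc E_x=\frac{p_x^2}2+W(q_x)+\frac12\sum_{y\sim x}V(q_y-q_x),
\]
and the force is $F_x=-\partial\mc H/\partial q_x$.

\begin{assumption}\label{pot}
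The potentials are smooth, $V$ is even, and $V(0)=W(0)=W'(0)=0$. There are constants $c,C>0$ such that $c\le W''\le C$ and $0\le V''\le C$.
\end{assumption}

\subsection{Generator and invariant measures}
For a site $x$ and a bond $b=(x,y)$, where $y=x+\ee_i$, set
\[
X_x=p_x\partial_{q_x}+F_x\partial_{p_x},\qquad R_b=p_y\partial_{p_x}-p_x\partial_{p_y},\qquad S_xg(\eta)=g(\eta^x)-g(\eta).
\]
Here $\eta^x$ is $\eta$ with $p_x$ replaced by $-p_x$. We identify a vector field with its vector of coefficients. The process has generator $n^2L$, where
\[
L=A+\gamma\sum_xS_x+\nu\sum_bR_b^2,\qquad A=\sum_xX_x,\qquad \gamma\ge0,\quad \nu>0 .
\]
It conserves $\mc H$ and the Lebesgue measure. The energy current across $b$ is $j_{x,i}-\nu(p_y^2-p_x^2)$, with
\[
j_{x,i}=-\tfrac12(p_x+p_y)V'(q_y-q_x).
\]
We write $j=(j_{0,i})_{i\le d}$ and $J_i=\sum_xj_{x,i}$.

The Gibbs measures $\mu^n_\theta\propto e^{-\mc H/\theta}$ are invariant. We recall some standard consequences of uniform convexity. Let $\pi$ be a finite volume Gibbs measure at temperature $\theta$, possibly tilted by a factor $\exp(-\frac12\sum_x|Y_x-a_x\eta_x|^2)$. The Hessian of $-\log\pi$ is bounded below, and its off-diagonal part is bounded and of range one. The Helffer--Sj\"ostrand formula \cite{hs}, conjugated with exponential weights, gives
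\begin{equation}\label{cov}
|\Cov_\pi(g,g')|\le C\sum_{x,y}e^{-c|x-y|}\|\nabla_xg\|_{L^2(\pi)}\|\nabla_yg'\|_{L^2(\pi)},
\end{equation}
uniformly in the volume, the boundary condition, $a$ and $Y$. The influence of the boundary condition thus decays exponentially. Each of these specifications has at most one Gibbs state on $\Z^d$ which is \emph{tempered}, that is, carried by configurations of subexponential growth.

Without tilt we call this state $\mu_\theta$. It is translation invariant and mixing, and it is the local limit of $\mu^n_{\theta_n}$ when $\theta_n\to\theta$. Let $h$ denote the differential entropy. The functions
\[
e(\theta)=\mu_\theta[\mc E_0],\qquad s(\theta)=\lim_n n^{-d}h(\mu^n_\theta)
\]
are of class $\mc C^1$, with $e(0^+)=0$ and $\frac12\le e'(\theta)=\theta s'(\theta)\le C$.

\subsection{Hydrodynamic equation}
Let $\kappa$ be continuous and bounded between two positive constants, and put $\mc K(\theta)=\int_0^\theta\kappa$. For a positive Lipschitz profile $\theta_0$ on the unit torus $\T^d$, equation \eqref{heat} has a unique solution $\Theta$ such that
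\begin{equation}\label{class}
\min\theta_0\le\Theta\le\max\theta_0,\qquad \mc K(\Theta)\in H^1((0,T)\times\T^d)\ \text{ for all }T,\qquad\Theta(0)=\theta_0 .
\end{equation}
This is classical: one regularizes the coefficients, applies the maximum principle and tests with $\partial_t\mc K(\Theta)$.

\section{Main results}

\subsection{Notations}
We write $\lesssim$ for an inequality up to a constant and $\tau_x$ for the shift. For a box $B$, let $\partial B$ be the set of its outer neighbors. Let $\Pi_b$ be the average along the flow of $R_b$, and $\Pi_B$ the average over all rotations of $(p_x)_{x\in B}$. If $\Pi_b\phi=0$, then $R_b^{-1}\phi$ is the primitive of $\phi$ with zero mean on circles, so that $|R_b^{-1}\phi|\le2\pi\Pi_b|\phi|$.

Enumerate $B$ along a nearest neighbor path. In Euler angles, the Haar measure of $SO(|B|)$ is the law of a product of independent rotations of bonds. Telescoping along this product gives
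\begin{equation}\label{euler}
\phi-\Pi_B\phi=\sum_{b\subset B}R_b\psi_b,
\end{equation}
where each $\psi_b$ is an integral of rotated copies of $\phi$ against a finite measure.

\subsection{Assumptions on initial data}
\begin{assumption}\label{init}
The initial law is the local Gibbs measure, with density proportional to $\exp(-\sum_x\mc E_x/\theta_0(x/n))$, where $\theta_0$ is positive and Lipschitz.
\end{assumption}
In the proof we shall condition the process on its past. We therefore call a sequence of initial laws \emph{admissible} if they are bounded by $e^{C_0n^d}\mu^n_{\theta_*}$ for some $C_0,\theta_*>0$. The dynamics preserves this bound, and local Gibbs measures satisfy it.

\subsection{Formulation of the hydrodynamic limit}
Assumption \ref{pot} is in force throughout.

\begin{theorem}[Green--Kubo formula]\label{GK}
The joint limit
\[
\kappa(\theta)=\nu+\lim_{n\to\infty,\ \lambda\downarrow0}\ \frac1{\theta^2n^d}\int_0^\infty e^{-\lambda t}\mu^n_\theta\big[J_1\,e^{tL}J_1\big]\,\dd t
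\]
exists, locally uniformly in $\theta>0$. The function $\kappa$ is continuous, and $\nu\le\kappa\le\nu+C/\nu$.
\end{theorem}

\begin{theorem}[Convergence of the energy profile and local equilibrium]\label{main}
Suppose that Assumption \ref{init} holds. Let $\Theta$ solve \eqref{heat} and \eqref{class}, with the conductivity of Theorem \ref{GK}. Let $\psi$ be either $\mc E_0$ or a bounded continuous local function. Then, for all $T>0$ and $\phi\in\mc C(\T^d)$,
\[
\lim_{n\to\infty}\E\int_0^T\bigg|\frac1{n^d}\sum_x\phi\Big(\frac xn\Big)\psi(\tau_x\eta(t))-\int_{\T^d}\phi(u)\,\mu_{\Theta(t,u)}[\psi]\,\dd u\bigg|\,\dd t=0 .
\]
\end{theorem}

\subsection{A priori bounds}
Consider admissible initial laws, and let $f=f_t$ be the Lebesgue density at time $t$. Expectations and norms $\|\cdot\|_p$ refer to this time, and $\|\cdot\|=\|\cdot\|_2$. For a quantity attached to a site, or to a bond at that site, we put
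\[
\av{\phi_x}=\frac1{Tn^d}\sum_x\int_0^T\E[\phi_x]\,\dd t .
\]
Let $\rho_b=R_bf/f$. Conservation of energy and the usual bound on the entropy production give
\begin{equation}\label{basic}
\av{\mc E_x}\lesssim1,\qquad\av{\rho_b^2}\lesssim n^{-2},\qquad \E[R_b\psi]=-\E[\rho_b\psi].
\end{equation}
Here and below, constants depend on the initial laws only through $C_0$ and $\theta_*$. By the last identity, and by the Poincar\'e inequality on the circle,
\begin{gather}
|\E[\phi-\Pi_b\phi]|\lesssim\|\rho_b\|\,\big\|\Pi_b|\phi-\Pi_b\phi|\big\|,\label{circle}\\
\int\big(\sqrt{f(\eta^x)}-\sqrt{f(\eta)}\big)^2\dd\eta\le\|\rho_b\|^2\qquad\text{for }x\in b.\label{hell}
\end{gather}
The next lemma, proved in Section \ref{pcold}, excludes very cold regions.

\begin{lemma}\label{cold}
Let $\ell_x=\log p_x^2$. Then $\av{1_{\{|\ell_x|\ge m\}}}\lesssim m^{-2-2/d}$ for $m\ge1$.
\end{lemma}

\section{Thermodynamic considerations and strategy of the proof}

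Define $\mc P$ and $\mc Q$, up to constants, by $\mc P'=\kappa/\theta$ and $\mc Q'=\sqrt\kappa/\theta$. Dividing \eqref{heat} by the temperature gives the Clausius--Duhem relation
\begin{equation}\label{CD}
\partial_ts(\Theta)=\Delta\mc P(\Theta)+|\nabla\mc Q(\Theta)|^2 .
\end{equation}
Suppose that we only know \eqref{CD} with the sign $\ge$. Multiplying back by $\Theta$, we find that $\Theta$ is a supersolution of \eqref{heat}. A supersolution whose total energy does not increase is a solution. It is therefore enough to prove an inequality.

The gain is the following. The bounds \eqref{basic} control the energy current only through $\av{\mc E_x^2}$. The entropy current is the energy current divided by the temperature, and they control it directly.

We proceed in four steps.
\begin{enumerate}
\item In Section \ref{sobs} we define a microscopic local entropy. Its time derivative is the sum of a non-negative production and a flux.
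\item In Section \ref{sforms} we classify the corrections of order $1/n$ to local equilibrium, and compute the flux which they carry.
\item In Section \ref{sCD} we obtain the inequality in the mean.
\item In Sections \ref{scomp} and \ref{send} we apply it conditionally on the past, and justify the multiplication by the temperature.
\end{enumerate}
The longer proofs are collected in Section \ref{stech}.

\section{Noisy observations and local entropy}\label{sobs}

\subsection{Observation of the system of oscillators}
Let $|\cdot|$ be the $\ell^1$ distance to the origin on the torus. Fix $r\in(0,\frac14)$ and let $\varphi(u)=(r-|u|)_+$. Everything below applies equally to the translates of this pyramid. For a \emph{level} $\sigma\in\R$ define
\[
Y_x=a_x\eta_x+\xi_x,\qquad a_x=e^{\sigma-|x|},
\]
where the $\xi_x=(\xi_x^q,\xi_x^p)$ are standard Gaussian vectors, independent of each other and of the process. We write $Y^\sigma$ when the level matters.

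We call $m=\sigma-|x|$ the \emph{depth} of $x$. Deep sites are seen almost exactly, and sites of very negative depth are almost invisible. An average $\av{\cdot}$ at depth $m$ is taken with $\sigma=m+|x|$. A hat denotes conditional expectation given $Y$, and $\E_\xi$ is the average over $\xi$ alone.

If $g$ is the density of $Y$, then $-\nabla\log g=\hat\xi$. All moments of $\hat\xi_x$ are bounded, whatever the law of $\eta$. De Bruijn's identity reads
\begin{equation}\label{bruijn}
\frac{\dd}{\dd\sigma}h(Y^\sigma)=\sum_x\big(2-\E|\hat\xi_x|^2\big).
\end{equation}
Since $\xi_x-\hat\xi_x=a_x(\hat\eta_x-\eta_x)$, at depth $m$ we have
\begin{equation}\label{coarse}
\av{|\xi_x-\hat\xi_x|^2}\lesssim e^{2m}.
\end{equation}
For a vector field $v=\sum_b\psi_bR_b$, integrate by parts first in $\eta$, using \eqref{basic}, and then in $\xi$. This gives
\begin{equation}\label{ibp}
\E\Big[\xi\cdot av+\Div v+\sum_b\psi_b\rho_b\,\Big|\,Y\Big]=0 .
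\end{equation}

\subsection{Properties of the observations}
The following two results are proved in Sections \ref{pLE} and \ref{pfine}. The first says that local equilibrium holds even conditionally on the entire observation.

\begin{proposition}\label{LE}
For admissible initial laws there are a subsequence and probability measures $\y_{t,u}$ on $(0,\infty)$ with the following property. Fix $m$, choose $(t,x)$ uniformly, and let $\pi$ be the conditional law of $\tau_x\eta$ given $Y^{m+|x|}$. Then
\[
(t,x/n,\tau_x\eta,\tau_x\xi,\pi)\longrightarrow(t,u,\eta,\xi,\mu_\theta(\,\cdot\,|\,Y))\quad\text{in law}.
\]
In the limit, given $(t,u)$, the temperature $\theta$ has law $\y_{t,u}$, the configuration $\eta$ has law $\mu_\theta$, the noise $\xi$ is independent, and
\begin{equation}\label{lin}
Y_y=e^{m+k\cdot y}\eta_y+\xi_y,\quad y\in\Z^d,\qquad k=-\nabla|u|\in\{-1,1\}^d .
\end{equation}
Under Assumption \ref{init} the same holds at $t=0$, with $\theta=\theta_0(u)$.
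\end{proposition}

The words \emph{odd} and \emph{even} at $x$ refer to the simultaneous change of sign of $p_x$ and $\xi^p_x$.

\begin{lemma}\label{fine}
Let $m\ge1$, and restrict the averages to sites with $m+|x|\le n/3$. There is a function $\alpha_x(\eta,\xi)$, odd at $x$, such that for every $p\ge2$
\[
\av{|\alpha_x|^p}\lesssim m^{-2-1/d},\qquad\av{|\hat\xi_x^p-\hat\alpha_x|^2}\lesssim e^{-m/2}n^{-2}.
\]
Moreover $\av{|\hat\xi_x|^2}\lesssim m^{-3/2}$.
\end{lemma}

Let $\theta^n(t,u)$ be the average of $p_y^2(t)$ over a box of side $l_n$ around $nu$. The measures $\mu_\theta$ are ergodic. Hence we can let $l_n\to\infty$, with $l_n=o(n)$, so slowly that for all bounded continuous local $\psi$
\begin{equation}\label{block}
\av{|\psi^{l_n}_x-\mu_{\theta^n(t,x/n)}[\psi]|}\to0 .
\end{equation}
Here $\psi_x^{l_n}$ is the average of $\psi\circ\tau_y$ over the box around $x$. By Lemma \ref{cold}, Jensen's inequality and the energy bound, $s(\theta^n)$ is bounded in $L^2(\dd\mathbb P\,\dd t\,\dd u)$.

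\subsection{The local entropy}
Define the random variable
\[
\mc S^n_t=\frac1{n^d}\sum_x\int_0^{rn}\Big(r-\frac\sigma n\Big)\big(2\cdot1_{\{\sigma<|x|\}}-\E_\xi|\hat\xi_x|^2\big)\,\dd\sigma .
\]
The Gaussian upper bound on the entropy gives $0\le h(Y^0)-h(\xi)\lesssim(\log n)^{d+1}$. So \eqref{bruijn} implies
\begin{equation}\label{Sh}
\E\mc S^n_t=\frac1{n^{d+1}}\int_0^{rn}h(Y^\sigma)\,\dd\sigma+c_n+o(1),
\end{equation}
with $c_n$ independent of time.

\begin{proposition}\label{entropy}
Put $s_*=s-\log(2\pi e)$. For admissible initial laws,
\[
\mc S^n_t-\int\varphi\, s_*(\theta^n(t,u))\,\dd u\longrightarrow0\quad\text{in }L^1(\dd\mathbb P\,\dd t).
\]
Under Assumption \ref{init} we also have $\E\mc S_0^n\to\int\varphi\,s_*(\theta_0)$.
\end{proposition}

\begin{proof}
By \eqref{coarse} and Lemma \ref{fine}, the depths $|m|\ge R$ contribute $O(R^{-1/2})$. At a fixed depth, Proposition \ref{LE} lets us approximate $\E_\xi|\hat\xi_x|^2$ by local functions, to which \eqref{block} applies. This proves the first claim with $s_*$ replaced by
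\[
I(\theta)=\int_\R\big(2\cdot1_{\{m<0\}}-\mu_\theta\E_\xi|\hat\xi_0|^2\big)\,\dd m ,
\]
computed with the observation \eqref{lin}. By reflection symmetry $I$ does not depend on $k$.

For a local Gibbs measure, the formula $\hat\xi_x=-a_x^{-1}\E[\nabla_x\log f\,|\,Y]$ controls all large depths. This gives the second claim, again with $I$. Finally, integrate \eqref{bruijn} over $\R$ for $f=\mu^n_\theta$. The result is
\[
h(\mu^n_\theta)-h(\xi)=\sum_x\int_\R\big(2\cdot1_{\{\sigma<|x|\}}-\E|\hat\xi_x|^2\big)\,\dd\sigma .
\]
Dividing by $n^d$ we obtain $I=s_*$.
\end{proof}

\subsection{Dynamics of the local entropy}
Set
\[
\beta_x=a_x\big(F_x(q)-F_x(q+\xi^q/a)\big)-\xi_x^q .
\]
The force is Lipschitz, so $|\beta_x|\lesssim\sum_{|y-x|\le1}|\xi^q_y|$. For $b=(x,y)$ set $\xi_b=(\xi_x^p,\xi_y^p)$ and
\[
M_b=\begin{pmatrix}0&a_x/a_y\\-a_y/a_x&0\end{pmatrix}.
\]
The flux will be expressed through
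\[
\Gamma_x=-(\xi_x^p-\hat\xi_x^p)(\beta_x-\hat\beta_x),\qquad
\Gamma_b=\hat\xi_b\cdot M_b\xi_b-\E[\xi_b\cdot M_b\xi_b\,|\,Y].
\]
All moments of these variables are bounded \emph{independently of the energy}. Below, $\sum_{b\,\mathrm{at}\,x}$ runs over the $d$ bonds $(x,x+\ee_i)$, $H(\cdot|\cdot)$ is the relative entropy, and $g^x$ is $g$ flipped at $x$.

\begin{proposition}\label{balance}
We have $\frac{\dd}{\dd t}h(Y)=n^2\sum_x(\mathsf P_x+\mathsf F_x)$, where
\[
\mathsf P_x=\gamma H(g|g^x)+\nu\sum_{b\,\mathrm{at}\,x}\E\hat\rho_b^2\ge0,\qquad
\mathsf F_x=\E\Gamma_x+\nu\sum_{b\,\mathrm{at}\,x}\E[\rho_b\Gamma_b].
\]
There is $c>0$ such that, at depth $m$ and for levels $\sigma\le rn$,
\begin{equation}\label{fluxbound}
\av{|n\mathsf F_x|^2}\lesssim1,\qquad\av{|n\mathsf F_x|}\lesssim(1+|m|)^{-1-c}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{The identity.} Let $\mc C(\eta)=-\E_\xi\log g(a\eta+\xi)$. This function is smooth and its derivatives grow polynomially. We have $\frac{\dd}{\dd t}h(Y)=n^2\E[L\mc C]$. The flips commute with the observation and contribute $H(g|g^x)$.

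Next, $\E[X_x\mc C]=a_x\E[p_x\hat\xi^q_x+F_x\hat\xi^p_x]$. Write $a_xp_x=Y_x^p-\xi_x^p$. Since $\hat\xi=-\nabla\log g$, both $\E[Y^p_x\hat\xi_x^q]$ and $\E[F_x(Y^q/a)\hat\xi^p_x]$ vanish. Moreover $\beta_x$ is independent of $\xi_x^p$. Therefore
\begin{equation}\label{XC}
\E[X_x\mc C]=\E[\hat\xi_x^p\beta_x]=\E\Gamma_x .
\end{equation}
Finally $aR_b=M_b(Y_b-\xi_b)$, where $Y_b=(Y_x^p,Y_y^p)$. Identity \eqref{ibp} with $v=R_b$ gives $-\hat\xi\cdot aR_b=\hat\rho_b+\Gamma_b$. Thus
\begin{equation}\label{RC}
-R_b\mc C=\E_\xi[\hat\rho_b+\Gamma_b],\qquad \E[R_b^2\mc C]=\E\hat\rho_b^2+\E[\rho_b\Gamma_b].
\end{equation}

\emph{A parity estimate.} Write $f=(1+o)\bar f$, with $\bar f$ even and $o$ odd at $x$. Then $|o|\le1$, and $\|o\|\le\|\rho_b\|$ by \eqref{hell}. Let $\bar\E$ refer to $\bar f$. Take $\alpha$ odd and $\beta$ even, and put $\tilde\alpha=\alpha-\bar\E[\alpha|Y]$, $\tilde\beta=\beta-\bar\E[\beta|Y]$. Then
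\begin{equation}\label{parity}
\E\Cov(\alpha,\beta\,|\,Y)=\E[\tilde\alpha\tilde\beta]-\E\big[\E[\tilde\alpha|Y]\,\E[\tilde\beta|Y]\big].
\end{equation}
We claim that both terms on the right are $\lesssim\|\rho_b\|\|\tilde\alpha\|_p\|\tilde\beta\|_{p'}$ when $\frac1p+\frac1{p'}=\frac12$. We also claim that the second is $\lesssim\|\rho_b\|^{4/3}\|\tilde\alpha\|_6\|\tilde\beta\|_6$.

The first term equals $\bar\E[o\tilde\alpha\tilde\beta]$, by parity. For the second, the event $\{\bar\E[o|Y]\le-\frac12\}$ has probability $\lesssim\|o\|^2$, and on it H\"older's inequality gives both bounds. The complement contributes at most
\[
2\,\bar\E\big[|\bar\E[o\tilde\alpha|Y]|\,|\bar\E[o\tilde\beta|Y]|\big].
\]
We get the first bound by dropping one factor $|o|$, and the second from $\|o\|_3^2\le\|o\|^{4/3}$.

\emph{The bounds.} Taking $(\alpha,\beta)=(\xi_x^p,\beta_x)$ gives the first bound in \eqref{fluxbound}. For $m\le0$, note that \eqref{coarse} also holds under $\bar f$, and that $\|\Gamma_b\|\lesssim\|\xi_b-\hat\xi_b\|_4$. Interpolating with higher moments, we get $\av{|n\mathsf F_x|}\lesssim e^{cm}$.

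For $m\ge2$, use Lemma \ref{fine} in \eqref{XC}:
\[
\E\Gamma_x=\bar\E[o\,\alpha_x\beta_x]-\E\Cov(\alpha_x,\beta_x\,|\,Y)+O(\|\hat\xi^p_x-\hat\alpha_x\|).
\]
With $p$ close to $2$, the parity estimate gives $\av{|n\E\Gamma_x|}\lesssim m^{-1-c}$.

To treat $\Gamma_b$, write $\xi=(\xi'+\xi'')/\sqrt2$ with independent standard Gaussians. Then $Y=(Y'+\xi'')/\sqrt2$, where $Y'$ is the observation at level $\sigma+\log\sqrt2$ with noise $\xi'$. Gaussian integration by parts gives
\[
\E[\xi_x^p\xi_y^p\,|\,Y]=2\,\E\big[(\xi'')^p_y\,\E[(\xi')^p_x|Y']\,\big|\,Y\big].
\]
Lemma \ref{fine} and interpolation now yield $\av{\Gamma_b^2}^{1/2}\lesssim m^{-1-c}$.
\end{proof}

\section{First order corrections to local equilibrium}\label{sforms}

\subsection{Closed forms}
In this subsection and the next, $\mu=\mu_\theta$ and norms refer to $\mu$. A \emph{closed form} is a translation covariant family $\omega_b\in L^2(\mu)$ with the following property: if finitely many local functions $\psi_b\in\mc C_c^\infty$ satisfy $\sum_bR_b\psi_b=0$, then $\sum_b\mu[\omega_b\psi_b]=0$. A closed form defines the functional
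\[
\Lambda\Big(\sum_bR_b\psi_b\Big)=-\sum_b\mu[\omega_b\psi_b].
\]
By \eqref{euler} and the Riesz theorem, each box $B$ has a potential $u_B\in L^2(\mu)$ such that
\[
\Pi_Bu_B=0,\qquad R_bu_B=\omega_b\ \text{ for }b\subset B,\qquad\Lambda(\phi)=\mu[u_B\phi]\ \text{ if }\Pi_B\phi=0 .
\]
The last formula extends $\Lambda$ to all such $\phi\in L^2(\mu)$. The part $o_x$ of $u_B$ which is odd at $x$ does not depend on $B\ni x$. It is also the odd part of $R_b^{-1}\omega_b$, for any $b\ni x$. The \emph{slope} $G\in\R^d$ and the \emph{dissipation} of $\omega$ are
\[
G_i=\Lambda(p_{\ee_i}^2-p_0^2),\qquad\mc D(\omega)=2\gamma\|o_0\|^2+\nu\sum_{b\,\mathrm{at}\,0}\|\omega_b\|^2 .
\]

\begin{lemma}\label{sub}
For bounded $\Phi$ we have $\Lambda(\Phi(p_{\ee_i})-\Phi(p_0))=G_i\,\partial_\theta\mu_\theta[\Phi(p_0)]$. If $G=0$, then $\|u_B\|^2=o(N^{d+2})$ for cubes $B$ of side $N$.
\end{lemma}

Let $A_B$ and $L_B$ be the parts of $A$ and $L$ made of the sites and bonds inside $B$. Let $g$ be a smooth compactly supported function of $(\eta_B,q_{\partial B})$. If $\Pi_BA_Bg=0$, then $\Lambda(Lg)$ is defined and equals $\mu[u_BL_Bg]+\partial_B(g)$, where
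\[
\partial_B(g)=\sum_{z\in\partial B}\mu[o_zp_z\partial_{q_z}g]-\nu\sum_{b\text{ joining $B$ to }\partial B}\mu[\omega_bR_bg].
\]
Given $\mathbf c\in\R^d$, we call $\omega$ \emph{$\mathbf c$-stationary} if $\Lambda(Lg)=\mu[(\mathbf c\cdot J)g]$ for all such $B$ and $g$. By parity, only finitely many terms of $J$ contribute. When $\mathbf c=0$ we say \emph{stationary}.

\begin{proposition}[Energy identity]\label{energy}
If $\omega$ is closed and $\mathbf c$-stationary and has slope zero, then $\mc D(\omega)=-\mathbf c\cdot\Lambda(j)$.
\end{proposition}

Lemma \ref{sub} and Proposition \ref{energy} are proved in Sections \ref{psub} and \ref{penergy}. With $\mathbf c=0$ we obtain the Liouville theorem: a stationary closed form of slope zero vanishes.

\subsection{Proof of Theorem \ref{GK}}
Take any sequences $n\to\infty$, $\lambda\to0$ and $\theta_n\to\theta$. In $L^2(\mu^n_{\theta_n})$ let $U=-(\lambda-L^*)^{-1}\mathbf c\cdot J$. Each current has the form $R_b\psi$ with $\|\psi\|\le C\theta_n$. Hence
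\[
\lambda\|U\|^2+\nu\sum_b\|R_bU\|^2\le-\mu^n_{\theta_n}[U\,\mathbf c\cdot J]\le C|\mathbf c|^2\theta_n^2n^d/\nu .
\]
Along a subsequence, $R_bU$ converges against local functions to a closed form. Its slope is zero because $U$ is translation invariant. Translation invariance and \eqref{cov} also give $|\mu^n_{\theta_n}[Ug]|\lesssim\lambda^{-1/2}$ for a fixed local $g$. So the limit is $\mathbf c$-stationary.

By the Liouville theorem there is only one such form. Therefore $\mu^n_{\theta_n}[Uj]$ has a limit which does not depend on the sequences. This gives locally uniform convergence, and hence continuity. The bounds on $\kappa$ follow from the last display. By cubic symmetry the limit form satisfies
\begin{equation}\label{Lj}
\Lambda(j)=-\theta^2(\kappa(\theta)-\nu)\,\mathbf c .
\end{equation}
\qed

\begin{corollary}\label{fourier}
A stationary closed form of slope $G$ satisfies
\[
\Lambda(j)-\nu G=-\kappa(\theta)G,\qquad\mc D(\omega)=\kappa(\theta)|G|^2/\theta^2 .
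\]
\end{corollary}

\begin{proof}
The formal sum $\theta^{-2}\sum_x(G\cdot x)\mc E_x$ defines the closed form $\omega^0_{(x,y)}=-G\cdot(y-x)\,p_xp_y/\theta^2$. This form has slope $G$ and dissipation $\nu|G|^2/\theta^2$, and its functional vanishes on $j$. It is $(-\mathbf c)$-stationary for $\mathbf c=G/\theta^2$. So $\omega-\omega^0$ is $\mathbf c$-stationary with slope zero, and zero slope makes it $\mc D$-orthogonal to $\omega^0$. Apply \eqref{Lj} and Proposition \ref{energy}.
\end{proof}

\subsection{Forms associated to the dynamics}
Consider admissible initial laws, and let $\mathbf m$ be the limit law of $(t,u,\eta)$ in Proposition \ref{LE}. By \eqref{basic}, along a further subsequence there are $\omega_b\in L^2(\mathbf m)$ such that
\begin{equation}\label{omega}
n\av{\rho_{x+b}\,\psi(t,x/n,\tau_x\eta)}\to\int\omega_b\psi\,\dd\mathbf m
\end{equation}
for bounded continuous local $\psi$. This extends to $\mathbf m$-a.e.\ continuous $\psi$ whose squares are uniformly integrable under $\av\cdot$. Since $\theta$ is a function of $\eta$, we obtain a covariant family in $L^2(\mu_\theta)$ for almost every $(t,u,\theta)$. We write $\overline\vartheta=\int\vartheta\,\dd\y_{t,u}$.

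\begin{proposition}\label{dyn}
For almost every $(t,u,\theta)$ this family is a stationary closed form. If $\vartheta\in\mc C^1(0,\infty)$ and $\theta\vartheta'(\theta)$ is bounded, then its slope $G(t,u,\theta)$ satisfies
\begin{equation}\label{slope}
\nabla_u\overline\vartheta=\overline{\vartheta'G}.
\end{equation}
\end{proposition}

\begin{proof}
By separability it is enough to check one identity at a time. Let $\chi\in\mc C_c^\infty(0,\infty)$, and let $B'$ be a large cube.

Suppose that $\sum_bR_b\psi_b=0$. This remains true if each $\psi_b$ is multiplied by $\chi(|B'|^{-1}\sum_{B'}p_y^2)$. Use \eqref{basic} and \eqref{omega}, and let $B'\uparrow\Z^d$. The cutoff tends to $\chi(\theta)$, which proves closedness for almost every $(t,u,\theta)$.

Now let $\Pi_BA_Bg=0$. Then $Lg=\sum_bR_b\psi_b$. Inside $B$ we take $\psi_b$ from \eqref{euler}. On the bond joining $x\in B$ to $z\in\partial B$ we take $\psi_b=\pm\int_0^{p_x}\partial_{q_z}g+\nu R_bg$. The only unbounded term is $|R_bg|\lesssim|p_z|1_{\{|p_x|\le C\}}$. Its square is uniformly integrable. Indeed, let $\Phi$ be bounded with $\Phi'\ge1_{[-C,C]}$, and let $E=\{p_x^2+p_z^2\ge R^2\}$. Applying \eqref{basic} to $p_z\Phi(p_x)1_E$ gives
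\[
\av{p_z^2\Phi'(p_x)1_E}\lesssim R^{-1}+n^{-1}.
\]
For smooth $\phi(t,u)$ compactly supported in time, $n\av{\phi\,Lg}=-n^{-1}\av{g\,\partial_t\phi}\to0$. This proves stationarity after integration in $\theta$.

To separate the temperatures, define
\begin{equation}\label{HB}
\mc H_B=\sum_{x\in B}\frac{p_x^2}2+\mc U_B,\qquad\mc U_B=\sum_{x\in B\cup\partial B}W(q_x)+\sum_{(x,y)\cap B\ne\emptyset}V(q_y-q_x),
\end{equation}
and apply the above in $B'$ to $g\,\chi(\mc H_{B'}/|B'|)$. The operator $L_{B'}$ commutes with the cutoff. For a bond joining $x\in B'$ to $z\in\partial B'$,
\[
\mu_\theta\big[p_z^2(p_x^2+|\partial_{q_z}\mc H_{B'}|^2)1_{\{\mc H_{B'}\le C|B'|\}}\big]\lesssim\theta
\]
uniformly in $\theta$, because for large $\theta$ the event has probability exponentially small in $|B'|$. The boundary term is therefore $O(|\partial B'|/|B'|)$. The cutoff tends to $\chi(e(\theta))$, and stationarity follows.

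Finally take $\Phi(p)=|p|^{2i\tau}$, with $\tau\in\R$. Then $\mu_\theta[\Phi]$ is a non-zero multiple of $\theta^{i\tau}$, since the Gamma function has no zeros. Compute the limit of $n\av{\phi\,(\Phi(p_{x+\ee_i})-\Phi(p_x))}$ in two ways: by summation by parts, and by \eqref{omega} with Lemma \ref{sub}. This gives \eqref{slope} for $\vartheta=\theta^{i\tau}$. Both $\log\theta$ and $G/\theta$ are square integrable. Fourier inversion in $\log\theta$ and dominated convergence give the general case.
\end{proof}

\subsection{The entropy flux}
The next result is the relation of Clausius between the flux of entropy and the flux of heat.

\begin{proposition}\label{clausius}
Let $\omega$ be a stationary closed form of slope $G$. Compute $\Gamma_0$ and $\Gamma_b$ for $\mu=\mu_\theta$ and the observation \eqref{lin}. Then
\[
\int_\R\Big(\mu[o_0\E_\xi\Gamma_0]+\nu\sum_{b\,\mathrm{at}\,0}\mu[\omega_b\E_\xi\Gamma_b]\Big)\dd m=-\frac{\kappa(\theta)}\theta\,k\cdot G .
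\]
\end{proposition}

\begin{proof}
Put $\Lambda_x(g)=\mu[o_xX_xg]-\nu\sum_{b\,\mathrm{at}\,x}\mu[\omega_bR_bg]$. If a local function $g$ is even in each momentum, then $\Pi_BA_Bg=0$, so that $\sum_x\Lambda_x(g)=0$. By density this holds for all such $g\in W^{1,4}(\mu)$.

Let $B=[-N,N]^d$. Observe only the sites of $2B$, with $a_y=e^{\sigma+k\cdot y}$, and let $\mc C_\sigma$ be the corresponding function $\mc C$ for $\mu$. By \eqref{RC}, $-R_b\mc C_\sigma=\E_\xi\Gamma_b$. We also have $X_x\mc C_\sigma=\E_\xi\Gamma_x$ for $x\in B$. To see this, apply \eqref{XC} to $(1+\epsilon\psi)\mu$ and differentiate at $\epsilon=0$. The variation of $\mc C$ drops out because $X_x$ preserves $\mu$, and the variations of the conditional expectations drop out by orthogonality.

Away from the boundary of $2B$,
\[
\nabla_x\mc C_\sigma=a_x\E_\xi\hat\xi_x=\theta^{-1}\E_\xi\,\mu[\nabla_x\mc H\,|\,Y].
\]
Use the first expression when $a_x\le1$. When $a_x\ge1$, use the second and compare $\nabla_x\mc H(\eta)$ with $\nabla_x\mc H(Y/a)$. We find that
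\[
\mc C'_\sigma=\mc C_\sigma-\frac1\theta\sum_{y\in2B}1_{\{a_y>1\}}\mc E_y\qquad\text{satisfies}\qquad\|\nabla_x\mc C'_\sigma\|_4\lesssim e^{-|\sigma+k\cdot x|}.
\]
Near the boundary of $2B$ the same argument gives $O(1)$.

Set $g=\mu[\int_{-3dN}^{3dN}\mc C'_\sigma\,\dd\sigma\,|\,\eta_B]$, which is even in each momentum. In the interior of $B$, derivatives commute with the conditional expectation. At the boundary there is an additional covariance, which \eqref{cov} controls. So $\|\nabla_xg\|_4\lesssim1$ for all $x$.

By \eqref{cov} again, at a fixed depth and for $x\in B$, the variables $\Gamma$ converge in $L^2$ to those of the infinite observation as $N\to\infty$. Let $\mathsf I$ be the integral in the statement. Far from $\partial B$ we obtain
\[
\Lambda_x(g)\to\mathsf I-\frac1\theta\Lambda_0\Big(\sum_y(k\cdot y)\mc E_y\Big)=\mathsf I-\frac1\theta\,k\cdot\big(\Lambda(j)-\nu G\big).
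\]
Since $|B|^{-1}\sum_x\Lambda_x(g)=0$, this limit vanishes. Corollary \ref{fourier} concludes the proof.
\end{proof}

\section{Proof of the hydrodynamic limit}

\subsection{The entropy inequality in the mean}\label{sCD}

\begin{proposition}\label{mean}
For admissible initial laws, the measures $\y_{t,u}$ satisfy
\[
\partial_t\overline s\ge\Delta\overline{\mc P}+|\nabla\overline{\mc Q}|^2
\]
in the sense of distributions on $(0,T)\times\T^d$. Under Assumption \ref{init} this holds on $[0,T)\times\T^d$, with initial datum $s(\theta_0)$.
\end{proposition}

\begin{proof}
Let $\phi(t)\ge0$ be smooth and compactly supported in $(0,T)$, or in $[0,T)$ in the second case. By \eqref{Sh} and Proposition \ref{balance},
\[
-\int\phi'\,\E\mc S^n_t\,\dd t-\phi(0)\E\mc S_0^n=\frac n{n^d}\sum_x\int\!\!\int_0^{rn}\phi\,(\mathsf P_x+\mathsf F_x)\,\dd\sigma\,\dd t+o(1).
\]
Proposition \ref{entropy} gives the limit of the left side.

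\emph{The flux.} By \eqref{fluxbound} we may pass to the limit at each fixed depth. By \eqref{parity}, we can replace $\Gamma_x$ by the odd variable $-\tilde\xi^p_x\tilde\beta_x$, at the price $n\av{\|\rho_b\|^{4/3}}\to0$. The two variables are also close in mean square, by \eqref{hell}.

By Proposition \ref{LE}, this variable and $\Gamma_b$ converge in law, jointly with $(t,x/n,\tau_x\eta,\tau_x\xi)$, to their equilibrium versions. Their moments are bounded. They can therefore be approximated in mean square by bounded continuous local functions, odd ones in the first case. An error $\delta$ in this approximation costs $O(\delta)$, by \eqref{basic} and \eqref{hell}. Now \eqref{omega} and Propositions \ref{dyn} and \ref{clausius} show that the flux term tends to
\[
-\iint\phi\,\nabla\varphi\cdot\overline{\kappa G/\theta}=-\iint\phi\,\nabla\varphi\cdot\nabla\overline{\mc P}.
\]

\emph{The production.} Keep only the depths $m\ge R$. For the site $x$ they fill an interval of levels of length $(n\varphi(x/n)-R)_+$. Let $\psi$ be a bounded Lipschitz local function, depending continuously on $(t,u)$, and evaluate it at $\tau_x(Y/a)$. Then
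\[
n^2\E\hat\rho_b^2\ge2n\E[\rho_b\psi]-\E\psi^2 .
\]
If $\psi$ is odd, the variational formula for the entropy gives
\[
n^2H(g|g^x)\ge n^2\E\big[2\psi/n+1-e^{-2\psi/n}\big]=4n\E\psi-2\E\psi^2+o(1).
\]
Replacing $Y/a$ by $\eta$ costs $O(e^{-R})$. Let $n\to\infty$, then $R\to\infty$, and optimize over $\psi$. The lower limit of the production term is at least
\[
\iint\phi\,\varphi\,\overline{\mc D(\omega)}=\iint\phi\,\varphi\,\overline{|\mc Q'G|^2}\ge\iint\phi\,\varphi\,|\nabla\overline{\mc Q}|^2,
\]
by Corollary \ref{fourier} and \eqref{slope}.

This proves the inequality against all small pyramids and their translates. They form an approximation of the identity, so the result follows.
\end{proof}

\subsection{Compactness}\label{scomp}
From now on Assumption \ref{init} holds.

\begin{lemma}
The laws of $s(\theta^n)$ are tight in $L^1([0,T]\times\T^d)$.
\end{lemma}

\begin{proof}
In view of the $L^2$ bound, it is enough to show that small increments in space and in time are small in measure.

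Let $\psi=e^{-p_0^2}$. By \eqref{circle}, $\av{e^{-p_x^2-p_{x+z}^2}}$ changes by $O(1/n)$ when $z$ moves to a neighbor in $\Z^d\setminus\{0\}$. Expanding the square,
\[
\av{|\psi^{l_n}_x-\psi^{l_n}_{x+y}|^2}\lesssim l_n^{-d}+(l_n+|y|)/n .
\]
Since $\mu_\theta[\psi]$ is strictly monotone, \eqref{block} settles the increments in space.

By Proposition \ref{entropy}, it remains to control the time increments of $\mc S^n_t$. Let $E$ be an event determined by the process up to time $t$. We claim that
\begin{equation}\label{submart}
\E\big[1_E(\mc S^n_{t+\delta}-\mc S^n_t)\big]\ge-\varpi(\delta)-o(1),
\end{equation}
uniformly in $E$ and $t\le T$, where $\varpi(\delta)\to0$ as $\delta\to0$. If $\mathbb P(E)\le n^{-4}$, this follows from $\|\mc S^n\|\lesssim n$.

Otherwise the conditioned law at time $t$ is admissible, with uniform constants. By \eqref{Sh} and Proposition \ref{balance}, the mean of its own functional $\mc S^n$ decreases in time $\delta$ by at most $\varpi(\delta)+o(1)$, with
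\[
\varpi(\delta)=C\int\min\big(\sqrt\delta,(1+|m|)^{-1-c}\big)\,\dd m .
\]
That functional is built from $\hat\xi^E=\E[\xi\,|\,Y,1_E]$ instead of $\hat\xi$. Since $0\le h(Y)-h(Y|1_E)\le\log2$, identity \eqref{bruijn} gives
\[
\sum_x\int_0^{rn}\E|\hat\xi^E_x-\hat\xi_x|^2\,\dd\sigma\le\log2 .
\]
By the Cauchy--Schwarz inequality the replacement costs $O(n^{-d}n^{(d+1)/2})=o(1)$. This proves \eqref{submart}.

Let $\Psi(y)=\log(1+e^y)$. Take $E=\{\mc S^n_t>y\}$, and integrate \eqref{submart} against $\Psi''(y)\,\dd y\,\dd t$. By uniform integrability, $\int_0^T\E[\Psi(\mc S^n_{t+\delta})-\Psi(\mc S^n_t)]\,\dd t$ vanishes as $n\to\infty$ and then $\delta\to0$. Hence so does
\[
\int_0^T\E\big[\Psi(\mc S^n_{t+\delta})-\Psi(\mc S^n_t)-\Psi'(\mc S^n_t)(\mc S^n_{t+\delta}-\mc S^n_t)\big]\,\dd t .
\]
The strict convexity of $\Psi$ ends the proof.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}\label{send}
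Let $\theta(t,u)$ be a limit in law of $\theta^n$. A priori it is random. Put $S=s(\theta)$, which belongs to $L^2(\dd\mathbb P\,\dd t\,\dd u)$. Call a time \emph{good} if it is a Lebesgue point of $t\mapsto S_t\in L^2(\dd\mathbb P\,\dd u)$. We also call $0$ good, with $S_0=s(\theta_0)$. By conservation of energy and Fatou's lemma,
\begin{equation}\label{total}
\E\int e(\theta_t)\le\int e(\theta_0)=\int e(\Theta_t)\qquad\text{for a.e. }t.
\end{equation}

\emph{Step 1: a conditional inequality.} Weight the process by a bounded continuous non-negative function of $\theta^n|_{[0,t]}$. The weighted law at time $t$ is admissible. By \eqref{block}, its measures $\y$ are the one-point laws of $\theta$ under the weighted limit. We apply Proposition \ref{mean} together with the inequality $|v|^2\ge2v\cdot\zeta-|\zeta|^2$. For good times $t<t'$ we obtain
\[
\E\int\phi\,(S_{t'}-S_t)\ge\E\int_t^{t'}\!\!\int\big(\mc P(\theta)\Delta\phi-2\mc Q(\theta)\Div(\phi\zeta)-\phi|\zeta|^2\big).
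\]
Here $\phi(u)\ge0$ and $\zeta(u)$ may be random, provided they are measurable with respect to $\theta|_{[0,t]}$ and bounded in $\mc C^2$.

By subdividing $[t,t']$ we may take $\zeta$ adapted and piecewise constant in time. By approximation we may then take the gradient of a spatial mollification of $\mc Q(\theta)$. With $\phi=1$ and a mollifier of the form $\varrho*\varrho$, this shows that $\nabla\mc Q(\theta)\in L^2$. Hence $\nabla\log\theta$ and $\nabla S$ are in $L^2$. Letting $\zeta\to\nabla\mc Q(\theta)$, we get
\begin{equation}\label{cond}
\E\int\phi\,(S_{t'}-S_t)\ge\E\int_t^{t'}\!\!\int\kappa(\theta)\big(\phi|\nabla\log\theta|^2-\nabla\phi\cdot\nabla\log\theta\big).
\end{equation}

\emph{Step 2: a convex test function.} Put $z=\mc K(\theta)$, $Z=\mc K(\Theta)$ and $\mathsf e=e\circ\mc K^{-1}$. Let $\iota$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\epsilon,\infty)$. For $R>\max\theta_0$ define
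\[
\chi(Z,z)=\int_z^Z\iota(Z-y)\,\mathsf e'(y)\,\dd y,\qquad
\Psi(Z,S)=\int_0^\theta\Big(1\wedge\frac Ry\Big)e'(y)\,\dd y-\delta\,\chi(Z,z).
\]
Then $\partial_S\Psi=\theta\wedge R+\delta\,\theta\,\iota(Z-z)$. This function is non-negative, bounded and Lipschitz in $(Z,S)$. It is non-decreasing in $S$ if $\delta=\delta(\epsilon)>0$ is small.

Take a partition $(t_i)$ of $[0,t]$ by good times, and an even spatial mollifier $\varrho$. On $[t_i,t_{i+1}]$ apply \eqref{cond} with $\phi=\varrho*\partial_S\Psi(Z_{t_i},\varrho*S_{t_i})$. By convexity, the left side is at most the expected increment of $\int\Psi(Z_{t_i},\varrho*S)$. Sum over $i$, and let the mesh vanish along partitions for which the step approximations of $S$ and $Z$ converge in $L^2$. Then remove $\varrho$. In this last limit $\phi$ converges boundedly in measure, and $\nabla\phi$ converges weakly in $L^2$. We obtain
\[
\E\int\Psi\,\Big|_0^t\ge\E\int_0^t\!\!\int\Big(\partial_Z\Psi\,\partial_tZ-\nabla z\cdot\nabla\frac{\partial_S\Psi}\theta\Big).
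\]

\emph{Step 3: comparison with $\Theta$.} The left side is non-positive by \eqref{total}. On the right, $-\nabla z\cdot\nabla(1\wedge R/\theta)\ge0$. Dividing by $\delta$ gives
\[
\E\int\chi(Z_t,z_t)\le\E\int_0^t\!\!\int\big(\partial_Z\chi\,\partial_tZ+\nabla z\cdot\nabla\iota(Z-z)\big),
\]
because \eqref{total} in fact bounds the left side by $-\delta\,\E\int\chi(Z_t,z_t)$.

Since $\mathsf e'$ is continuous, $\partial_Z\chi=\iota(Z-z)\mathsf e'(Z)+o(1)$ uniformly as $\epsilon\to0$. Moreover $\mathsf e'(Z)\partial_tZ=\Delta Z$. The right side is therefore
\[
-\E\int_0^t\!\!\int\iota'(Z-z)|\nabla(Z-z)|^2+o(1)\le o(1).
\]
Letting $\epsilon\to0$ we find $\E\int(e(\Theta_t)-e(\theta_t))_+=0$. With \eqref{total}, this forces $\theta=\Theta$.

For bounded $\psi$ the theorem now follows from \eqref{block}. In particular it holds for $\mc E_0\wedge R$. By conservation of energy,
\[
\av{\mc E_x-\mc E_x\wedge R}\to\frac1T\int_0^T\!\!\int\mu_{\Theta}[\mc E_0-\mc E_0\wedge R],
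\]
and the right side vanishes as $R\to\infty$. This gives the case $\psi=\mc E_0$. \qed

\section{Proofs of the technical results}\label{stech}

\subsection{Proof of Lemma \ref{cold}}\label{pcold}
For a bond $b=(z,z')$, the difference $\ell_z-\ell_{z'}$ depends only on the angle. So \eqref{circle} gives
\begin{equation}\label{nn}
\mathbb P(|\ell_z-\ell_{z'}|\ge R)\lesssim e^{-R/2}(1+\|\rho_b\|).
\end{equation}
Let $\phi_z=(|\ell_z-\ell_x|-m/4)_+^2$, and suppose that $x\notin b$. The function $\sqrt{\phi_z}$ is $1$-Lipschitz in $\ell_z$, and $\ell_z$ has the same finite variance on every circle. Hence $\Pi_b|\phi_z-\Pi_b\phi_z|\lesssim(\Pi_b\phi_z)^{1/2}$. Since $\Pi_b\phi_z=\Pi_b\phi_{z'}$, inequality \eqref{circle} gives
\[
|(\E\phi_z)^{1/2}-(\E\phi_{z'})^{1/2}|\lesssim\|\rho_b\|.
\]
Sum along a shortest path from $x$ to $x+y$, using \eqref{nn} for the first bond. We get
\[
\av{\phi_{x+y}}\lesssim e^{-cm}+|y|^2/n^2 .
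\]
By admissibility, $\mathbb P(\sum_z|\ell_z|\ge R)\le e^{Cn^d-R/4}$. This proves the lemma for $m\ge C'n^d$. It also shows that, outside an event of probability $e^{-n^d}$, the average of $|\ell_z|$ over any box of side $C''nm^{-1/d}$ is at most $m/2$. In that case $|\ell_x|\ge m$ forces the average of $\phi_z$ over such a box around $x$ to be at least $m^2/16$. Markov's inequality concludes the proof. \qed

\subsection{Displacement of one oscillator}
The noise does not move the positions. We move them by reversing one velocity for a short time. Put $|\eta|_a^2=\sum_ya_y^2|\eta_y|^2$. If $\Xi$ is bounded, then $\widetilde\Xi(\eta)=\E_\xi\Xi(a\eta+\xi)$ has bounded derivatives of every order for this norm.

\begin{lemma}\label{move}
Fix a depth $m$ and $\epsilon\in(0,1]$. Let $g=g_{t,x}$ be bounded by $1$ and $1$-Lipschitz for $|\cdot|_a$. Then
\[
|\av{g(\eta-2\epsilon X_x(\eta))-g(\eta)}|\lesssim n^{-1}\av{g^2}^{1/2}+n^{-2}+e^m\epsilon^{3/2}.
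\]
\end{lemma}

\begin{proof}
The times $t\le n^{-2}$ contribute $O(n^{-2})$. For the others, start from the configuration at time $t_-=t-\epsilon/n^2$. Run the dynamics generated by $L$ and by $L-2X_x$ for a time $\epsilon$, with the same noise. Call the results $\eta$ and $\eta'$, with densities $f_t$ and $f'$.

The second generator is the first one conjugated by the flip at $x$. Markov semigroups contract the Hellinger distance, so \eqref{hell} gives
\[
D:=\|\sqrt{f'}-\sqrt{f_t}\|_{L^2(\dd\eta)}\le\|\rho_b(t_-)\|+\|\rho_b(t)\|.
\]
Also $|\E g(\eta')-\E g(\eta)|\le2D\|g\|+D^2$. This accounts for the first two terms.

The drift is Lipschitz for $|\cdot|_a$, and the noise is linear and local, with constants independent of $n$. By It\^o's formula and Gronwall's lemma, $\av{|\eta'-\eta|_a^2}\lesssim e^{2m}\epsilon^2$ during the whole interval. Insert this bound in the equation for $\eta'-\eta$. Apart from the source $-2X_x$, its terms contribute $O(e^{2m}\epsilon^3)$ in mean square. By the energy bound, the vector $X_x$ varies along the path by $O(\epsilon)$ in mean square. Hence
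\[
\av{|\eta'-\eta+2\epsilon X_x(\eta)|_a^2}\lesssim e^{2m}\epsilon^3.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{LE}}\label{pLE}
Tightness follows from the energy bound. Let $\zeta\in\mc C_c^\infty$ be a local function centered at $x$. Let $\Xi$ be a function of $(t,x,Y)$ with $|\Xi|\le1$, and let $\mc Z$ be one of the fields $R_b$, $X_y$ near $x$. Then $\av{\mc Z(\widetilde\Xi\zeta)}\to0$, uniformly in $\Xi$. For $R_b$ this follows from \eqref{basic}. For $X_y$, Lemma \ref{move} and Taylor's formula bound it by $C((n\epsilon)^{-1}+\sqrt\epsilon)$.

Now $\mc Z(\widetilde\Xi\zeta)=\E_\xi[\Xi\,(\mc Z\zeta+\zeta\,\xi\cdot a\mc Z)]$. Taking the supremum over $\Xi$, we see that in any limit, almost surely,
\begin{equation}\label{inv}
\int(\mc Z\zeta+\zeta\,\xi\cdot a\mc Z)\,\dd\pi=0,
\end{equation}
where $\xi$ stands for $Y-a\eta$. In the limit, $\pi$ is the conditional law of $\eta$ given $(t,u,\pi,Y)$. It is tempered and has finite second moments, so $\zeta$ need only have compact support in the variables on which it depends. Identity \eqref{inv} passes to Lie brackets of rotations. It therefore holds for $R_{yz}=p_z\partial_{p_y}-p_y\partial_{p_z}$, for all $y\ne z$.

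Taking $\Xi$ independent of $Y$ shows that the law of $\eta$ given $(t,u)$ satisfies \eqref{inv} with $a=0$. Its momenta are rotation invariant. By Schoenberg's theorem they are independent centered Gaussians with a random variance $\theta$. By Lemma \ref{cold}, $0<\theta<\infty$.

The next argument applies both to this law and to $\pi$. Choose $N$ sites $z$ on a ray along which $a_z$ decreases exponentially, away from $y$ and from the variables of $\zeta$. Let $\theta_N$ be the average of their $p_z^2$, and let $\chi\in\mc C_c^\infty(0,\infty)$. Apply \eqref{inv} to $R_{yz}$ and $\zeta p_z\chi(\theta_N)$, average over $z$, and let $N\to\infty$. Since $\chi$ is arbitrary, we obtain
\begin{equation}\label{dlr}
\int\chi(\theta)\big(\partial_{p_y}\zeta+\zeta\,(a_y\xi_y^p-\theta^{-1}\partial_{p_y}\mc H)\big)\,\dd\pi=0 .
\end{equation}
Now take \eqref{inv} for $X_y$ and $\zeta\chi(\theta_N)$, and subtract \eqref{dlr} for $F_y\zeta$. This gives the analogue of \eqref{dlr} for $q_y$, with $p_y\zeta$ in place of $\zeta$. The factor $p_y$ can be removed, since $p_y\ne0$ almost surely.

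These integration by parts formulas identify the conditional densities in every box. Given $\theta$, the measure is a tempered Gibbs state for $\mc H/\theta+\frac12\sum_y|Y_y-a_y\eta_y|^2$. By uniqueness, $\eta$ has law $\mu_\theta$ given $(t,u,\theta)$, and $\pi(\cdot\,|\,\theta)=\mu_\theta(\cdot\,|\,Y)$. Finally, $\theta$ is a function of $Y$: it is the mean of $(Y_z^p/a_z)^2$ along the opposite ray. So $\theta$ is constant under $\pi$.

For a local Gibbs measure the integration by parts formulas hold directly in the limit, with $\theta=\theta_0(u)$. \qed

\subsection{Proof of Lemma \ref{fine}}\label{pfine}
We may assume that $m$ is large. Let $l=\lfloor m^{1-1/(4d)}\rfloor$. Take a straight path $x=z_0,\dots,z_l=y$ along which $|z|$ increases, so that $a_y=e^{-l}a_x$. Consider the conditions
\[
e^{-l/20}\le|p_x|,|p_y|\le e^{l/20},\qquad|F_x|\le e^{l/20},\qquad\min_i|p_{z_i}|\ge e^{-m/8}.
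\]
Let $\chi\in[0,1]$ be a product of smooth even cutoffs, equal to $1$ when these conditions hold and to $0$ when one of them fails by a factor $2$. If only the last one fails, then $|\ell_z-\ell_{z'}|\ge m/(8l)$ on some bond of the path. By Lemma \ref{cold}, the energy bound and \eqref{nn},
\begin{equation}\label{bad}
\av{1-\chi}\lesssim l^{-2-2/d}+e^{-l/10}+le^{-m/(16l)}\lesssim m^{-2-1/d}.
\end{equation}

\emph{The momentum.} Consider the vector field
\[
v=\frac\chi{a_x}\Big(\partial_{p_x}-\frac{p_x}{p_y}\partial_{p_y}\Big)=\sum_{i<l}\frac{\chi\,p_x}{a_x\,p_{z_i}p_{z_{i+1}}}R_{z_iz_{i+1}}=:\sum_b\psi_bR_b .
\]
It satisfies $|\Div v|+\sum_b|\psi_b|\lesssim e^{-m/2}$. Define
\[
\alpha_x=\xi_x^p-\xi\cdot av-\Div v=(1-\chi)\xi_x^p+\chi e^{-l}\frac{p_x}{p_y}\xi_y^p-\Div v .
\]
This function is odd at $x$, and \eqref{bad} bounds its moments. By \eqref{ibp}, $\hat\xi^p_x-\hat\alpha_x=-\E[\sum_b\psi_b\rho_b\,|\,Y]$. This proves the first two estimates.

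\emph{The position.} Let $\Xi$ be $\hat\xi_x^q$ truncated to $[-1,1]$, and put
\[
g=a_x^{-1}\partial_{q_x}\widetilde\Xi=\E_\xi[\Xi\,\xi_x^q].
\]
Then $\av{\Xi^2}\le\av g$ and $\av{g^2}\le\av{\Xi^2}$. Let $\epsilon\le\epsilon_0=e^{-m+l/10}$. For $\tau\in[0,1]$, let $g_\tau$ be $g$ evaluated after replacing $(q_x,p_x)$ by $(q_x-2\epsilon p_x,\,p_x-2\tau\epsilon F_x)$.

The derivatives of $\chi$ are $O(e^{m/8})$. So Lemma \ref{move} applies to a multiple of $\chi g$, and the displacement changes $\chi$ by $O(e^{-m/2})$ in the mean. Therefore
\[
|\av{\chi g}-\av{\chi g_1}|\lesssim n^{-1}\av{\Xi^2}^{1/2}+n^{-2}+e^{-m/4}.
\]
Next, $\partial_\tau g_\tau=-2\epsilon F_x\partial_{p_x}g_\tau+O(a_x\epsilon^2|F_x|)$, whence
\[
\chi\,\partial_\tau g_\tau=-2\epsilon a_xF_x\,v\cdot\nabla g_\tau+O(e^{-l/2}).
\]
Integrating by parts with \eqref{basic} gives $|\av{\chi g_1}-\av{\chi g_0}|\lesssim e^{-l/2}$.

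Finally, $-2a_xp_xg_0$ is the derivative in $\epsilon$ of a bounded function. The average of $\chi g_0$ over $\epsilon\in[0,\epsilon_0]$ is thus $O(e^{-l/20})$. Together with \eqref{bad}, these bounds give
\[
\av{\Xi^2}\lesssim n^{-2}+m^{-2-1/d}\lesssim m^{-2}.
\]
H\"older's inequality yields $\av{|\hat\xi_x^q|^2}\lesssim\av{\Xi^2}^{3/4}\lesssim m^{-3/2}$. \qed

\subsection{Proof of Lemma \ref{sub}}\label{psub}
Write $u=u_B$ and $\ee=\ee_i$, and let $\mathsf w_{xy}$ exchange $p_x$ and $p_y$. The function $\mathsf d=u\circ\mathsf w_{0\ee}-u\in L^2(\mu)$ does not depend on $B$.

The map $\mc T=\tau_\ee\mathsf w_{0\ee}$ preserves $\mu$ and fixes $p_0$. On the other variables it acts as a product of mixing shifts. By the mean ergodic theorem,
\[
\frac1l\sum_{k<l}\mathsf d\circ\mc T^k\to\bar{\mathsf d}(p_0):=\mu[\mathsf d\,|\,p_0]\quad\text{in }L^2 .
\]
This sum is the change of $u$ when $p_0$ is carried to $l\ee$ by adjacent exchanges. To complete $\mathsf w_{0,l\ee}$, we carry $p_{l\ee}$ back by the inverse of a move of the same kind. Hence
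\begin{equation}\label{swap}
u\circ\mathsf w_{0,l\ee}-u=l\big(\bar{\mathsf d}(p_0)-\bar{\mathsf d}(p_{l\ee})\big)+o(l)\quad\text{in }L^2 .
\end{equation}

Let $\ee'$ be another unit vector, and exchange the bond $(0,\ee')$ with its translate by $l\ee$. Rotating the first bond before the exchange amounts to rotating the second one after it. Each rotation changes $u$ by $O(1)$. So \eqref{swap} implies that $\bar{\mathsf d}(p_0)+\bar{\mathsf d}(p_{\ee'})$ is rotation invariant. Expanding in Hermite polynomials, we find that $\bar{\mathsf d}(p)$ is a multiple of $p^2-\theta$.

Now $\Lambda(\Phi(p_\ee)-\Phi(p_0))=\mu[\bar{\mathsf d}\,\Phi]$. The choice $\Phi=p^2$ gives $\bar{\mathsf d}=G_i(p^2-\theta)/(2\theta^2)$, which is the first claim.

If $G=0$, then by \eqref{swap} any exchange of two momenta in $B$ changes $u$ by $o(N)$. By conjugation, so does any rotation of two momenta. Kac's walk on the sphere of $\R^M$, which rotates a uniformly chosen pair of coordinates by a uniform angle, has spectral gap at least $1/(2M)$ \cite{ccl}. Therefore $\|u\|^2\le|B|\,o(N^2)$. \qed

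\subsection{Proof of Proposition \ref{energy}}\label{penergy}
Let $B=[-4N,4N]^d$, $Q=[-2N,2N]^d$ and $Q^+=[-2N-1,2N+1]^d$. Put $M=|B|$ and $\Pi=\Pi_B$. The potential $u_B$ lacks the component which is invariant under rotations of the momenta. Steps 1 and 2 recover this component from stationarity. Step 3 tests the resulting equation against a regularization of its solution.

\emph{Step 1: an elliptic problem on the energy shells.} Write $\mc H_B=K+\mc U$ as in \eqref{HB}, and put $k=2K/M$. A \emph{shell} is a level set of $(\mc H_B,q_{\partial B})$. Fix a smooth cutoff
\[
\chi=\chi_1(\mc H_B/M)\,\chi_2(|q_{\partial B}|^2/M),
\]
where $\chi_1$ and $\chi_2$ equal $1$ near $e(\theta)$ and $0$ respectively, and have small supports. Then $\chi\to1$ in probability. On the shells in the support of $\chi$, the maximum of $K$ is of order $M$, and $\sum_{z\in\partial B}|\partial_{q_z}\mc U|^2\lesssim M$.

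On functions of $(q,K)$ consider the commuting fields $D_x=\partial_{q_x}-(\partial_{q_x}\mc U)\partial_K$, for $x\in B\cup\partial B$. Write $D=(D_x)_{x\in B}$ and $\Delta=D\cdot D$. A shell projects onto the convex domain $\{q_B:K>0\}$. There $D$ is the gradient, and the measure has density proportional to $K^{M/2-1}$. We have $A_Bw=p\cdot Dw$ and
\[
\mc Lw:=\Pi A_B^2w=k\Delta w+F\cdot Dw .
\]
Given a smooth function $\phi(\eta_{Q^+})\in L^2(\mu)$, we solve
\[
\mc Lw=\chi\,\big(\Pi\phi-\mu[\phi\,|\,\text{shell}]\big).
\]
The operator $M\mc L$ is the restriction to rotation invariant functions of
\[
\sum_{x,y\in B}(p_y\partial_{q_x}+F_x\partial_{p_y})^2,
\]
which commutes with rotations. Brackets of these fields with the same $x$ give all rotations of $p$, since $\partial_{q_x}F_x\ne0$. Brackets with the same $y$ give $F_x\partial_{q_{x'}}-F_{x'}\partial_{q_x}$. So H\"ormander's condition holds on the shell, which is compact and connected. By \cite{hor} there is a unique smooth solution of mean zero. It is rotation invariant, and the subelliptic estimates make it depend smoothly on the shell. It is thus a smooth function of $(q,K)$ up to $K=0$. We claim that $g_\phi=A_Bw$ satisfies
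\begin{equation}\label{ell}
\|g_\phi\|^2+\|L_Bg_\phi\|^2+\sum_{x\in B}\|\partial_{p_x}g_\phi\|^2+\sum_{z\in\partial B}\|\partial_{q_z}g_\phi\|^2\lesssim\|\phi\|^2 .
\end{equation}

Bochner's identity for the weight $K^\alpha$ reads
\[
\int\Big(\Delta w+\alpha\frac{F\cdot Dw}K\Big)^2K^\alpha=\int\Big(|D^2w|^2+\alpha\frac{\mc U''(Dw,Dw)}K+\alpha\frac{(F\cdot Dw)^2}{K^2}\Big)K^\alpha .
\]
For $\alpha=M/2\pm1$, the bracket on the left is $\mc Lw/k\pm F\cdot Dw/K$. Its second term is absorbed by the last term on the right. Hence, for every smooth $w$ on these shells,
\begin{equation}\label{boch}
\|kD^2w\|+\|\sqrt kDw\|\lesssim\|\mc Lw\|,\qquad\|D^2w\|+\|Dw\|\lesssim\|\mc Lw/k\| .
\end{equation}
The noise inside $B$ multiplies each term $p_xD_xw$ by a bounded constant. Also
\[
A_Bg_\phi-\mc Lw=\sum_{x,y\in B}(p_xp_y-k\delta_{xy})D_xD_yw,
\]
and the norm of the right side is $\lesssim\|kD^2w\|$. This bounds the first two terms of \eqref{ell}.

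For the other two terms we need
\begin{equation}\label{aux}
\|\mc Lw/k\|\lesssim\|\phi\|,\qquad M\|\partial_K\Pi\phi\|^2\lesssim\|\phi\|^2 .
\end{equation}
Let $K'$ be the kinetic energy of the $M'\ge M/2$ sites of $B\setminus Q^+$. It is independent of $\phi$, so $\|\Pi\phi/k\|\le\|\phi/k\|\lesssim\|\phi\|$. By concavity, $K$ exceeds half of its maximum on a fraction at least $2^{-M}$ of the domain $\{K>0\}$. H\"older's inequality then gives $\mu[k^{-2}\,|\,\text{shell}]\lesssim1$, and the first bound of \eqref{aux} follows. For the second, differentiate the conditional density of the momenta in $Q^+$:
\[
\partial_K\Pi\phi=\Pi\Big[\phi\,\Big(\frac{M'/2-1}{K'}-\frac{M/2-1}K\Big)\Big].
\]
Given $K$, the ratio $K'/K$ has a beta law, and the last factor has mean zero and variance $\lesssim M/K^2$. This proves \eqref{aux}.

For $z\in\partial B$ we have the commutation relations
\begin{align*}
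\mc L\partial_Kw&=\partial_K\mc Lw-\tfrac2M\Delta w,\\
\mc LD_zw&=D_z\mc Lw+\tfrac2M(\partial_{q_z}\mc U)\Delta w+\sum_{x\in B}(\partial_{q_z}\partial_{q_x}\mc U)D_xw .
\end{align*}
The left sides have mean zero on each shell. In estimating them we may therefore discard the derivatives of $\chi\mu[\phi\,|\,\text{shell}]$, which are constant on shells. Using $|\Delta w|^2\le M|D^2w|^2$, \eqref{boch} and \eqref{aux}, we get
\[
M\|\sqrt kD\partial_Kw\|^2+\sum_{z\in\partial B}\|\sqrt kDD_zw\|^2\lesssim\|\phi\|^2 .
\]
This completes the proof of \eqref{ell}, because
\[
\partial_{p_x}g_\phi=D_xw+p_x\,p\cdot D\partial_Kw,\qquad\partial_{q_z}g_\phi=p\cdot DD_zw+(\partial_{q_z}\mc U)\,p\cdot D\partial_Kw .
\]

\emph{Step 2: the full potential.} For any $g\in\mc C_c^\infty$ depending on $(\eta_B,q_{\partial B})$, let
\[
\mathsf T(g)=\mu[u_BL_Bg]+\partial_B(g)-\mu[(\mathbf c\cdot J)g].
\]
By $\mathbf c$-stationarity, $\mathsf T(g)$ depends only on $\Pi A_Bg$. By \eqref{ell} and Lemma \ref{sub}, $|\mathsf T(g_\phi)|\le o(N^{1+d/2})\|\phi\|$. So the formula
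\[
\mu[u\phi]=\mu[\chi u_B\phi]-\mathsf T(g_\phi)
\]
defines a function $u$ of $\eta_{Q^+}$, with
\begin{equation}\label{unorm}
\|u\|=o(N^{1+d/2}).
\end{equation}
If $\Pi\phi=0$, then $g_\phi=0$. Hence, for $b\subset Q^+$ and $x\in Q^+$, the derivative $R_bu$ and the odd part of $u$ at $x$ are the conditional expectations of $\chi\omega_b$ and $\chi o_x$ given $\eta_{Q^+}$.

Let $g\in\mc C_c^\infty$ depend on $\eta_Q$, and take $\phi=Lg$. Then $\phi$ has mean zero on shells, and $\Pi A_Bg_\phi=\Pi A_B(\chi g)$. So $\mathsf T(g_\phi)=\mathsf T(\chi g)$, which means that
\begin{equation}\label{eq}
\mu[uAg]-2\gamma\sum_x\mu[\chi o_xg]-\nu\sum_b\mu[\chi\omega_bR_bg]=\mu[\chi(\mathbf c\cdot J)g]-\partial_B(\chi g).
\end{equation}
In the last term only $\chi$ is differentiated, so $|\partial_B(\chi g)|\lesssim N^{-1/2}\|g\|$.

\emph{Step 3: the localized energy estimate.} Write $\phi^\flat=\mu[\phi\,|\,\eta_Q]$. The marginal of $\mu$ on $Q$ is uniformly log-concave. It is preserved by the field $A^\flat$ whose forces are $F_x^\flat$. These differ from $F_x$ only on the outer layer of $Q$, and $|\partial_{q_y}F^\flat_x|\lesssim e^{-c|x-y|}$ by \eqref{cov}. For $\sigma\in[0,N]$ define, on the $L^2$ space of this marginal,
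\[
\mc N=\sum_{x\in Q}\varkappa_x\nabla_x^*\nabla_x,\qquad\varkappa_x=e^{|x|_\infty-\sigma},\qquad\mc G\phi=(1+\mc N)^{-1}\phi^\flat,
\]
and let $\|v\|_{\mc N}^2=\mu[v\mc Nv]$. The spectral theorem gives
\begin{equation}\label{LP}
\int\|\mc G\phi\|_{\mc N}^2\,\dd\sigma\le\|\phi\|^2 .
\end{equation}
The domain of $\mc N$ is $H^2$, with core $\mc C_c^\infty$, and multiplication by $|\eta|$ maps $H^1$ into $L^2$. So we may take $g=v:=\mc Gu$ in \eqref{eq}. On the outer layer $\varkappa_x\ge e^N$. With an exponentially small error we can therefore replace $A$ by $A^\flat$, and drop the bonds which leave $Q$.

Let $\mc Z=\sum_k\mc Z_k\partial_k$ be a Lipschitz field which preserves the marginal, where $k$ runs over the coordinates. Then
\begin{equation}\label{comm}
\mu[\mc Zv\,(1+\mc N)v']+\mu[\mc Zv'\,(1+\mc N)v]=\sum_{i,k}\varkappa_i\,\mu\big[\partial_i\mc Z_k\,(\partial_iv\,\partial_kv'+\partial_iv'\partial_kv)\big].
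\end{equation}
Take $\mc Z=A^\flat$ and $v'=v$. The weights $\varkappa_i$ and $\varkappa_k$ are comparable whenever $\partial_i\mc Z_k\ne0$. Each term on the right is a function of the positions times $\partial_{q_y}v\,\partial_{p_x}v$. By parity, one of these two factors must carry the odd part of $v$ at $x$, which is $\mc G(\chi o_x)$. Hence
\[
|\mu[uA^\flat v]|\lesssim\|v\|_{\mc N}\Big(\sum_{x\in Q}\|\mc G(\chi o_x)\|_{\mc N}^2\Big)^{1/2}.
\]
Taking $\mc Z=R_b$ and $v'=\mc G(\chi\omega_b)$ in \eqref{comm} gives in the same way
\[
\sum_{b\subset Q}\big|\mu[\chi\omega_bR_bv]-\mu[\chi\omega_b\,\mc G(\chi\omega_b)]\big|\lesssim\|v\|_{\mc N}\Big(\sum_{b\subset Q}\|\mc G(\chi\omega_b)\|_{\mc N}^2\Big)^{1/2}.
\]
By \eqref{LP} and \eqref{unorm}, the average over $\sigma\in[0,N]$ of each right side is $\lesssim N^{-1}\|u\|N^{d/2}=o(N^d)$.

Let $\mathsf j_x$ be the part of $\mathbf c\cdot J$ which is proportional to $p_x$, so that $\mu[\mathsf j_xo_x]=\mathbf c\cdot\Lambda(j)$. We have shown that
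\[
\frac1N\int_0^N\Big(\sum_{x\in Q}\mu\big[\chi(2\gamma o_x+\mathsf j_x)\,\mc G(\chi o_x)\big]+\nu\sum_{b\subset Q}\mu\big[\chi\omega_b\,\mc G(\chi\omega_b)\big]\Big)\dd\sigma=o(N^d).
\]
Each term is bounded. As $|x|_\infty-\sigma\to+\infty$, the terms at $x$ vanish. Indeed $\chi o_x$ and $\chi\omega_b$ have mean zero in the momenta at $x$ and $b$, and on such functions $\mc N\gtrsim\varkappa_x$. As $|x|_\infty-\sigma\to-\infty$, the terms at $x$ add up to $\mc D(\omega)+\mathbf c\cdot\Lambda(j)+o(1)$. This follows by approximating $o_x$ and $\omega_b$ with smooth local functions $\psi$, for which $\|\mc G\psi-\psi\|\le\|\psi\|_{\mc N}$.

The left side is therefore
\[
\frac{(2N)^d}{d+1}\big(\mc D(\omega)+\mathbf c\cdot\Lambda(j)\big)+o(N^d),
\]
and the proposition follows. \qed

\begin{thebibliography}{99}
\bibitem{b} C. Bernardin, \emph{Hydrodynamics for a system of harmonic oscillators perturbed by a conservative noise}, Stochastic Process. Appl. 117 (2007).
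\bibitem{bo1} C. Bernardin and S. Olla, \emph{Fourier's law for a microscopic model of heat conduction}, J. Stat. Phys. 121 (2005).
\bibitem{bo2} C. Bernardin and S. Olla, \emph{Transport properties of a chain of anharmonic oscillators with random flip of velocities}, J. Stat. Phys. 145 (2011).
\bibitem{blr} F. Bonetto, J. L. Lebowitz and L. Rey-Bellet, \emph{Fourier's law: a challenge to theorists}, Mathematical Physics 2000, Imperial College Press, 2000.
\bibitem{ccl} E. Carlen, M. C. Carvalho and M. Loss, \emph{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. 191 (2003).
\bibitem{dl} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{dms} J. Dolbeault, C. Mouhot and C. Schmeiser, \emph{Hypocoercivity for linear kinetic equations conserving mass}, Trans. Amer. Math. Soc. 367 (2015).
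\bibitem{fn} E. Feireisl and A. Novotn\'y, \emph{Weak--strong uniqueness property for the full Navier--Stokes--Fourier system}, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{ffl} J. Fritz, T. Funaki and J. L. Lebowitz, \emph{Stationary states of random Hamiltonian systems}, Probab. Theory Related Fields 99 (1994).
\bibitem{ggm} A. Giunti, C. Gu and J.-C. Mourrat, \emph{Quantitative homogenization of interacting particle systems}, Ann. Probab. 50 (2022).
\bibitem{gsv} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory 51 (2005).
\bibitem{gpv} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. 118 (1988).
\bibitem{hs} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).
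\bibitem{h} D. Heydecker, \emph{Pathological large deviations of the KMP process in dimension $d\ge2$}, arXiv:2605.26652.
\bibitem{hol} R. Holley, \emph{Free energy in a Markovian model of a lattice spin system}, Comm. Math. Phys. 23 (1971).
\bibitem{hor} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).
\bibitem{kos} T. Komorowski, S. Olla and M. Simon, \emph{Macroscopic evolution of mechanical and thermal energy in a harmonic chain with random flip of velocities}, Kinet. Relat. Models 11 (2018), arXiv:1609.02413.
\bibitem{kos2} T. Komorowski, S. Olla and M. Simon, \emph{The hydrodynamic limit for the energy transport in a stochastically perturbed harmonic chain of oscillators}, arXiv:2609.11229.
\bibitem{k} E. Kosygina, \emph{The behavior of the specific entropy in the hydrodynamic scaling limit}, Ann. Probab. 29 (2001).
\bibitem{lo} C. Liverani and S. Olla, \emph{Toward the Fourier law for a weakly interacting anharmonic crystal}, J. Amer. Math. Soc. 25 (2012).
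\bibitem{os} S. Olla and M. Sasada, \emph{Macroscopic energy diffusion for a chain of anharmonic oscillators}, Probab. Theory Related Fields 157 (2013).
\bibitem{v} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. Ser. 283, Longman, 1993.
\bibitem{yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991).
\end{thebibliography}

\end{document}
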